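# The least singular value of an iid matrix: universality under two moments and the exact rate of convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao and Vu proved that the least singular value of a square iid matrix obeys Edelman's law up to an error $O(n^{-c})$, assuming a very high moment. We show that convergence holds with no assumption beyond finite variance. With $4+\delta$ moments we find the exact correction of order $1/n$, uniformly in the threshold. The entries may be real or complex, and they may be discrete.

## 1. Introduction

Let $\mathbb F=\mathbb R$ (put $\beta=1$) or $\mathbb F=\mathbb C$ (put $\beta=2$). An $\mathbb F$-valued variable $\xi$ is *normalized* if $\mathbb E\xi=0$, $\mathbb E|\xi|^2=1$ and, in the complex case, $\mathbb E\xi^2=0$. Let $\gamma$ be the normalized Gaussian. Let $A$ be an $n\times n$ matrix of independent copies of $\xi$, and put
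$$F_n(t)=\mathbb P\big(n\sigma_{\min}(A)^2\le t\big),\qquad F(t)=\begin{cases}1-e^{-t/2-\sqrt t},&\mathbb F=\mathbb R,\\ 1-e^{-t},&\mathbb F=\mathbb C.\end{cases}$$
Edelman [E] proved $F_n\to F$ for $\xi=\gamma$. The best previous results that we know for other laws are the following.

- Tao and Vu [TV, Theorem 1.3] proved $\sup_t|F_n-F|=O(n^{-c})$ for a small $c>0$, assuming $\mathbb E|\xi|^{C_0}<\infty$. They note that $C_0=10^4$ suffices.
- Wang [Wa] obtained the rate $n^{-1/2+\delta}$ for entries with subexponential tails.
- Edelman, Guionnet and Péché [EGP] found the $1/n$ correction at fixed $t$, for complex entries with subexponential tails and an independent Gaussian component.
- Under finite variance alone, the order of magnitude of the small singular values is known (Rebrova–Tikhomirov [RT], Tatarko [Ta], Fernandez–Polavarapu [FP]).
- For random signs, He and Cheng [HC] and Gong [Go] recently proved the Spielman–Teng conjecture, following work of Sah, Sahasrabudhe and Sawhney [SSS]. They obtain the one-sided bound $F_n(x^2)\le x\big(1-\frac{1+o(1)}{2n}\big)$ for $e^{-cn}\le x\le n^{-c}$.

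We prove two theorems.

**Theorem 1.** For every normalized $\xi$, we have $\sup_{t\ge0}|F_n(t)-F(t)|\to0$.

**Theorem 2.** Let $\xi$ be normalized, with $\mathbb E|\xi|^p<\infty$ for some $2<p\le5$. If $p>4$, put $\alpha=\mathbb E\xi^4-\frac72$ in the real case and $\alpha=\mathbb E|\xi|^4-2$ in the complex case. If $p\le4$, put $\alpha=0$. Then for every $\delta>0$,
$$\sup_{t>0}\Big|F_n(t)-F(t)-\frac{\alpha}{n}\,tF'(t)\Big|\le C_{\xi,p,\delta}\;n^{1-p/2+\delta}.$$

Wang's rate therefore needs only three moments, and it improves for every $p>3$. For $p>4$,
$$n\sup_t|F_n(t)-F(t)|\longrightarrow|\alpha|\sup_t tF'(t),$$
so the rate is exactly $1/n$ unless $\alpha=0$. In the complex case the coefficient agrees with [EGP], and no Gaussian component is needed. For random signs we get, uniformly in $x\ge 0$,
$$\mathbb P(\sqrt n\,\sigma_{\min}(A)\le x)=1-e^{-x-x^2/2}\Big(1+\frac{5(x+x^2)}{4n}\Big)+O(n^{-3/2+\delta}).$$
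Our error is additive, so it does not recover [HC, Go] at very small $x$. We do not claim that the exponent is optimal for $p<4$.

**Method.** As in [TV], we sample rows of the inverse and apply a central limit theorem to the sample. Theorem 1 then follows from a delocalization estimate that needs only two moments.

For Theorem 2 we apply Richardson extrapolation twice. Extrapolation in the sample size removes the sampling error for smooth statistics. A bounded number of Gaussian columns turns the event of interest into such a statistic. Extrapolation in the number of Gaussian columns then removes those columns.

The last step adapts the net argument of Rudelson and Vershynin [RV] and Götze's symmetrization of quadratic forms [Gö]. Schur complement criteria with one deleted row are also used in [SSS, HC, Go], in the last two together with Fourier estimates.

**Conventions.** Constants $C,c>0$ may depend on the law of $\xi$ and on fixed parameters, but not on $n$ or $t$. We take $n$ large and put $L=\lceil\log^2n\rceil$. A quantity is *negligible* if it is $O(n^{-D})$ for every $D$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability.

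"Iid" means that the entries are independent copies of $\xi$. Estimates for iid matrices also apply to their adjoints and to Gaussian matrices, since $\bar\xi$ and $\gamma$ are normalized. We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, $\|\cdot\|$ for the operator norm, and $\mathbf g$ for a vector of independent copies of $\gamma$.

We use Talagrand's inequality in the following form [TV, Appendix E]. A convex 1-Lipschitz function of independent variables of modulus at most $K$ deviates from its median by at least $r$ with probability at most $4e^{-r^2/16K^2}$.

## 2. Delocalization from two moments

Fix $K_0$ such that $\mathbb P(|\xi|\le K_0)\ge\frac12$ and such that $\xi$, conditioned on this event, has nondegenerate covariance on $\mathbb R^\beta$.

**Lemma 3.** If $0\preceq P\preceq I$ is deterministic and $X$ is an iid vector, then $\mathbb P(X^*PX\le c\operatorname{tr}P)\le Ce^{-c\operatorname{tr}P}$.

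*Proof.* Let $J=\{a:|X_a|\le K_0\}$. By Chernoff's bound, $\sum_{a\in J}P_{aa}\ge\frac14\operatorname{tr}P$ except with probability $e^{-c\operatorname{tr}P}$. Condition on such a $J$ and on the coordinates outside $J$. Then $|P^{1/2}X|$ is a convex 1-Lipschitz function of bounded independent variables, with second moment at least $c\operatorname{tr}P$. Talagrand's inequality shows that its median is at least $c\sqrt{\operatorname{tr}P}-C$, and then gives the claim. ∎

For a matrix $B$, put $P_K(B)=(I+nK^{-2}BB^*)^{-1}$.

**Lemma 4.** Let $1\le K\le n/8$ be an integer, and let $B$ be iid with both dimensions in $[n-K,n]$. Then for every $a$,
$$\mathbb P\big(\operatorname{tr}P_K(B)\le K/256\big)\le2^{-K},\qquad \mathbb P\big(P_K(B)_{aa}>CK/n\big)\le Ce^{-cK}.$$

*Proof.* Let $Y_a^*$ be row $a$ of $B$, and let $B_a$ be $B$ without this row. The Sherman–Morrison formula gives
$$P_K(B)_{aa}=\big(1+nK^{-2}\,Y_a^*P_K(B_a^*)Y_a\big)^{-1}.\tag{1}$$
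Deleting a row of $B$ increases $P_K(B^*)$ in the semidefinite order, and increases its trace by at most 1. The traces of $P_K(B)$ and $P_K(B^*)$ differ by the difference of the dimensions.

We prove the first bound for all dimensions in $[n-2K,n]$. Suppose that $\operatorname{tr}P_K(B)\le K/256$. Then at least half of the indices satisfy $P_K(B)_{aa}\le K/(64n)$. By exchangeability, with conditional probability at least $4^{-K}$ all of $1,\dots,K$ are such indices.

Let $B'$ be $B$ without its first $K$ rows, and put $P'=P_K(B'^*)$. On the event just described, (1) and the facts above give
$$\operatorname{tr}P'\le4K,\qquad Y_a^*P'Y_a\ge63K\quad(1\le a\le K).$$
Conditioning on $B'$ and applying Markov's inequality to each of the $K$ rows shows that this has probability at most $(4/63)^K$. Hence $\mathbb P(\operatorname{tr}P_K(B)\le K/256)\le(16/63)^K$.

The second bound follows from (1), the first bound for $B_a^*$, and Lemma 3. ∎

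We record two consequences. The projection $\Pi$ onto $\ker B^*$ satisfies $\Pi\preceq P_K(B)$. So, if $K\ge L$ in Lemma 4,
$$\max_a\Pi_{aa}\le CK/n\quad\text{w.o.p.}\tag{2}$$
Next, if both dimensions lie in $[n-L,n]$, then w.o.p.
$$\max_aP_L(B)_{aa}\le CL/n,\quad\text{and } nBB^*\text{ has at least }cL\text{ eigenvalues in }[0,CL^2].\tag{3}$$
Indeed, the eigenvalues above $D^2L^2$ contribute at most $2D^{-2}\operatorname{tr}P_{DL}(B)\le CL/D$ to $\operatorname{tr}P_L(B)$, and we take $D$ to be a large constant. For real entries, an eigenvalue count of this kind is also proved in [FP].

**Lemma 5.** Let $y$ have at most $n$ independent coordinates, with $|\mathbb Ee^{i\operatorname{Re}(\bar xy_a)}|\le e^{-c\rho|x|^2}$ for $|x|\le c$. Let $\Pi$ be an orthogonal projection of rank $d$ with $\max_a\Pi_{aa}\le r^2/L$. Then
$$\mathbb P(|\Pi y|\le r)\le e\,(1+c'\rho/r^2)^{-d/2}+\text{negligible}.$$
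The hypothesis on $y$ holds with $\rho=1$ for copies of $\xi$ or of $\gamma$.

*Proof.* We have $\mathbb Ee^{-|\Pi y|^2/r^2}=\mathbb E\exp\big(i\sqrt{2\beta}\operatorname{Re}((\Pi\mathbf g)^*y)/r\big)$. W.o.p. all coordinates of $\sqrt{2\beta}\,\Pi\mathbf g/r$ have modulus at most $c$. Integrating first in $y$ bounds the expression by $\mathbb Ee^{-c\rho|\Pi\mathbf g|^2/r^2}$ plus a negligible term. Now apply Markov's inequality. ∎

## 3. Sampling, and the proof of Theorem 1

Let $B$ be an $n\times N$ matrix of full column rank, with columns $X_i$. Let $R_i$ be the rows of $(B^*B)^{-1}B^*$, so that $|R_i|^2=((B^*B)^{-1})_{ii}$. Put
$$H_i=\frac NnR_i^*R_i,\qquad H_S=\frac1{|S|}\sum_{i\in S}H_i\quad(S\subset[N]).$$
Then $H_{[N]}$ has the same nonzero eigenvalues as $(nB^*B)^{-1}$.

Let the columns of $U$ be an orthonormal basis of $\{X_{s+1},\dots,X_N\}^\perp$, chosen as a function of these vectors. Put $M=U^*[X_1,\dots,X_s]$. By the Schur complement formula, the leading $s\times s$ block of $(B^*B)^{-1}$ is $(M^*M)^{-1}$. This gives the projection identity of [TV]:
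$$H_{[s]}\ \text{ and }\ \frac N{ns}(M^*M)^{-1}\ \text{ have the same nonzero eigenvalues.}\tag{4}$$

*Proof of Theorem 1.* Let $K_i$ be the least integer $K\ge1$ with $P_K(A^*)_{ii}\le CK/n$, where $C\ge8$ is as in Lemma 4. The inequality is automatic for $K>n/8$. Hence $\bar K=\frac1n\sum_iK_i^2$ has bounded expectation.

Suppose that $A$ is singular. The projection $\Pi$ onto $\ker A$ has trace at least 1 and satisfies $\Pi_{ii}\le CK_i/n$. By Cauchy–Schwarz, at least $cn/\bar K$ of the $\Pi_{ii}$ are nonzero. For each such $i$, column $i$ lies in the span of the other columns. By (2) and Lemma 5 with $r=n^{-1/4}$, a given column does so with probability $O(n^{-1/4})$. By Markov's inequality, $A$ is invertible with probability tending to 1.

When $A$ is invertible, take $B=A$ and $\Lambda=1/(n\sigma_{\min}(A)^2)$. The identity $\frac1x=\frac{K^2}{K^2+x}\big(\frac1x+\frac1{K^2}\big)$ gives $(nA^*A)^{-1}\preceq(1+\Lambda)P_K(A^*)$ for all $K\ge1$. Therefore $|R_i|^2\le CK_i(1+\Lambda)$. For a uniformly random $s$-subset $S$,
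$$\mathbb E_S|H_S-H_{[n]}|^2\le\frac1{sn}\sum_i|R_i|^4\le\frac{C\bar K(1+\Lambda)^2}{s}.$$
By exchangeability of the columns, $\Lambda_s=\|H_{[s]}\|$ satisfies
$$\mathbb E\Big[\mathbf 1_{\{A\text{ invertible}\}}\Big|\frac{1+\Lambda_s}{1+\Lambda}-1\Big|^2\Big]\le\frac Cs.\tag{5}$$

By (4), $1/\Lambda_s=s\sigma_{\min}(M)^2$. Fix $s$. By (2), the largest row norm of $U$ tends to 0 in probability. Lindeberg's central limit theorem, applied conditionally on $U$, shows that $M$ converges in law to an $s\times s$ Gaussian matrix.

Let $n\to\infty$ and then $s\to\infty$. By (5) and Edelman's theorem, $1/\Lambda$ converges in law to the distribution $F$. The convergence is uniform because $F$ is continuous. ∎

## 4. Expansions of smooth functions

From now on we assume the hypotheses of Theorem 2. Fix a small $\varepsilon>0$ and put
$$k=\lceil10/\varepsilon\rceil,\qquad \mathcal E=n^{1-p/2+O(\varepsilon)},\qquad \kappa=\begin{cases}\mathbb E|\xi|^4-\mathbb E|\gamma|^4,&p>4,\\0,&p\le4.\end{cases}$$
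**In exponents, the constant implied by $O(\varepsilon)$ is always absolute.** In particular it does not depend on $k$. Multiplicative constants may depend on $k$.

**Lemma 6.** Let $B$ be an iid $n_1\times n_2$ matrix with $n-\sqrt n\le n_2\le n_1-k$ and $n_1\le n$. With probability $1-O(n^{-4})$, $B$ has full column rank and $((B^*B)^{-1})_{ii}\le n^\varepsilon$ for all $i$.

*Proof.* This entry equals $|\Pi X_i|^{-2}$, where $\Pi$ projects onto the orthogonal complement of the other columns. The rank of $\Pi$ exceeds $k$, and by (2) its diagonal is $O(n^{-1/2})$ w.o.p. Lemma 5 gives $\mathbb P(|\Pi X_i|\le n^{-\varepsilon/2})=O(n^{-5})$. Take a union bound over $i$. ∎

Call a smooth function $g$ of at most $n^{1+O(\varepsilon)}$ variables in $\mathbb F$ *tame* if there is $\tau=n^{-1/2+O(\varepsilon)}$ such that, for every $j\ge0$, its real partial derivatives of order $j$ are bounded by $C_jn^{O(\varepsilon)}\tau^j$.

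Let $\partial_{a,x}$ be the real directional derivative in the direction $xe_a$. Define
$$\mathcal A_a=\tfrac16\,\mathbb E\,\partial_{a,\xi}^3,\qquad \mathcal B_a=\tfrac1{24}\,\mathbb E\big(\partial_{a,\xi}^4-\partial_{a,\gamma}^4\big),$$
except that $\mathcal A_a=0$ if $p\le3$, and $\mathcal B_a=0$ if $p\le4$.

**Lemma 7.** Let $X$ have independent coordinates, distributed as $\xi$ on a set $J$ and as $\gamma$ elsewhere. If $g$ is tame, then
$$\mathbb Eg(X)=\mathbb E\Big(1+\sum_{a\in J}(\mathcal A_a+\mathcal B_a)+\sum_{a,b\in J,\ a<b}\mathcal A_a\mathcal A_b\Big)g(\mathbf g)+O(\mathcal E).$$

*Proof.* We use Lindeberg's replacement and suppress factors $n^{O(\varepsilon)}$. Let $\mathbb E_b$ be the expectation when the first $b$ coordinates of $J$ have law $\xi$ and all others are Gaussian. Put $\mathcal C_b=\mathcal A_b+\mathcal B_b$.

Expand $g$ in coordinate $b$ about 0, to order $j=\lceil p\rceil-1$. The remainder at $x$ is at most $C\min(|\tau x|^j,|\tau x|^{j+1})\le C|\tau x|^p$. The first two real moments of $\xi$ and $\gamma$ agree. Restoring a centered Gaussian in coordinate $b$ changes the expectation of $\mathcal C_bg$ by $O(\tau^5)$. Hence
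$$\mathbb E_bg-\mathbb E_{b-1}g=\mathbb E_{b-1}\mathcal C_bg+O(\tau^p).$$
For $p\le3$, summing over $b$ finishes the proof. For $p>3$, apply the same formula to derivatives of $g$:
$$\mathbb E_{b-1}\mathcal C_bg=\mathbb E_0\mathcal C_bg+\sum_{a<b}\mathbb E_{a-1}\mathcal C_a\mathcal C_bg+O(|J|\tau^{p+3}),$$
$$\mathbb E_{a-1}\mathcal C_a\mathcal C_bg=\mathbb E_0\mathcal A_a\mathcal A_bg+O(\tau^7+|J|\tau^9).$$
The total error is $O(|J|\tau^p+|J|^2\tau^{p+3}+|J|^2\tau^7+|J|^3\tau^9)=O(\mathcal E)$. ∎

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ that equals 1 on $(-\infty,1]$ and 0 on $[2,\infty)$. Put $\chi(v)=\vartheta(n^{-4\varepsilon}|v|)$.

**Lemma 8.** Let $\mathbf X$ have at most $n$ rows and a bounded number of columns, with independent entries of law $\xi$ or $\gamma$. Let $U$ and $Q\succeq0$ be deterministic, with all diagonal entries of $UU^*$ and $Q$ at most $n^{-1+3\varepsilon}$. Put $V=(U^*\mathbf X,\mathbf X^*Q\mathbf X)$.

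Suppose that $\phi$ is supported in $\{|v|\le n^{O(\varepsilon)}\}$ and that its $j$-th derivatives are at most $C_jn^{(j+1)O(\varepsilon)}$ on the range of $V$. Then $\phi(V)$ is a tame function of $\mathbf X$. Moreover, $\mathbb E\chi(V)=1-O(\mathcal E)$.

*Proof.* Positivity of $Q$ gives $|(Q\mathbf X)_{al}|^2\le Q_{aa}(\mathbf X^*Q\mathbf X)_{ll}$ and $|Q_{ab}|\le n^{-1+3\varepsilon}$. So, on the support of $\phi(V)$, the first derivatives of $V$ are at most $n^{-1/2+O(\varepsilon)}$ and the second derivatives are at most $n^{-1+O(\varepsilon)}$. Higher derivatives vanish. The chain rule gives tameness.

For Gaussian $\mathbf X$ we have $|V|<n^{4\varepsilon}$ w.o.p., because $UU^*$ and $Q$ have trace at most $n^{3\varepsilon}$. On that event $\chi(V)=1$ and its derivatives vanish. Now apply Lemma 7. ∎

**Lemma 9.** Assume $p>4$ and $k+2\le q\le n^{13\varepsilon}$. Let $\Pi$ project onto the orthogonal complement of the columns of an iid $n\times(n-q)$ matrix, and let $\Gamma$ be the leading $2\times2$ block of $n\Pi$. Let $\pi$ be a fixed polynomial of degree at most 3 on Hermitian $2\times2$ matrices. Suppose that its average under conjugation by the unitary group of $\mathbb F^2$ is zero. Then
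$$\mathbb E\pi(\Gamma)=O(n^{-1/2+O(\varepsilon)}).$$
Also,
$$\mathbb E\sum_a\Pi_{aa}^2=\frac{q(q+2/\beta)}n+O(n^{-3/2+O(\varepsilon)}).$$

*Proof.* Let $\mathbf Y^*$ consist of the first two rows of the matrix, and let $B'$ consist of the others. Condition on $B'$ satisfying Lemma 6. Put $Q=(nB'^*B')^{-1}$ and $Z=\mathbf Y^*Q\mathbf Y$. The Woodbury formula gives $\Gamma=(n^{-1}I+Z)^{-1}$.

By (2), $\operatorname{tr}\Gamma\le n^{14\varepsilon}$ w.o.p. By Lemma 8 with $U=0$, we may therefore replace $\pi(\Gamma)$ by
$$\chi(Z)\,\vartheta(n^{-14\varepsilon}\operatorname{tr}\Gamma)\,\pi(\Gamma)$$
at a total cost $O(\mathcal E)$, and this function of $\mathbf Y$ is tame. By Lemma 7 with $p=3$, making $\mathbf Y$ Gaussian costs $O(n^{-1/2+O(\varepsilon)})$. The law of $Z$ is then invariant under conjugation, as are the cutoffs. So the expectation vanishes.

For the second claim, take $\pi(\Gamma)=\Gamma_{11}^2-\Gamma_{11}\Gamma_{22}-\frac2\beta|\Gamma_{12}|^2$. Its average is a linear combination of $(\operatorname{tr}\Gamma)^2$ and $\operatorname{tr}\Gamma^2$. It vanishes at $I$. At a rank-one projection it equals $\frac38-\frac18-\frac28=0$ over $\mathbb R$, and $\frac13-\frac16-\frac16=0$ over $\mathbb C$. So the average is identically zero.

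When $\Pi$ has rank $q$,
$$\sum_{a,b}\Big(\Pi_{aa}\Pi_{bb}+\frac2\beta|\Pi_{ab}|^2\Big)=q(q+2/\beta).$$
By (2), the terms with $a=b$ contribute $O(n^{-1+O(\varepsilon)})$ in expectation. Exchangeability and the first claim give $\mathbb E\Gamma_{11}^2=q(q+2/\beta)+O(n^{-1/2+O(\varepsilon)})$, as required. ∎

## 5. Matrices with a few Gaussian columns

Let $\Phi_m(t)$ be the probability that $n\sigma_{\min}^2>t$ after $m$ columns of $A$ are replaced by independent Gaussian columns. Thus $\Phi_0=1-F_n$, and $\Phi_n$ is the Gaussian probability.

**Proposition 10.** For $m\in\{k,2k\}$ and $0<t\le L^3$,
$$\Phi_m(t)=\Phi_n\big((1+\kappa/n)t\big)+O(\mathcal E).$$

### 5.1 An exact formula

Write the matrix as $[\mathbf X,B]$, where $\mathbf X$ has $m$ columns and $B$ has $N=n-m$ columns. If $B$ is rank deficient, then $\sigma_{\min}=0$. In that case we define all the statistics of $B$ below to be 0.

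Otherwise, let $x_1\le\dots\le x_N$ be the nonzero eigenvalues of $nBB^*$, with orthonormal eigenvectors $v_j$. Let the columns of $U$ be an orthonormal basis of $\ker B^*$. When $x_1>t$, put
$$Q=\sum_j\frac{v_jv_j^*}{x_j-t},\qquad Y=U^*\mathbf X,\qquad Z=\mathbf X^*Q\mathbf X.$$
Since $I-B(B^*B-t/n)^{-1}B^*=UU^*-tQ$, the Schur complement criterion gives
$$n\sigma_{\min}^2>t\iff x_1>t\ \text{ and }\ Y^*Y\succ\tfrac tnI+tZ.\tag{6}$$

Suppose that $\mathbf X$ is Gaussian. Then $Y$ is a square Gaussian matrix independent of $Z$. We claim that for $Z_0\succeq0$,
$$\mathbb P(Y^*Y\succ Z_0)=\mathbb E_w\exp\big(-\tfrac\beta2\operatorname{tr}[Z_0(I+ww^*)]\big),$$
where $w=0$ in the complex case and $w=\mathbf g/|\gamma|\in\mathbb R^m$ in the real case, with $\mathbf g$ and $\gamma$ independent.

In the complex case this is immediate, because $Y^*Y$ has density proportional to $e^{-\operatorname{tr}W}$ on $W\succ0$. In the real case the density is proportional to $(\det W)^{-1/2}e^{-\operatorname{tr}W/2}$. Shift $W$ by $Z_0$, write $\det(W+Z_0)^{-1/2}\propto\int e^{-w^*(W+Z_0)w/2}dw$, and use
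$$\int_{W\succ0}e^{-\operatorname{tr}[W(I+ww^*)]/2}\,dW\propto(1+|w|^2)^{-(m+1)/2}.$$
The right side is proportional to the density of $\mathbf g/|\gamma|$. The case $Z_0=0$ fixes the constant.

Now integrate over the independent Gaussian vectors $\mathbf X^*v_j$. With $r=|w|^2$, we obtain
$$\Phi_m(t)=\mathbb E\Big[e^{-\beta t(m+r)/(2n)}\,f_{t,tr}(H_{[N]})\Big],\tag{7}$$
where
$$f_{t,u}(T)=\mathbf 1_{\{tT\prec I\}}\det(I-tT)^{\beta m/2}\det(I+uT)^{-1/2}.$$
This also holds for $m=n$, with the factor $f_{t,tr}$ omitted.

### 5.2 Extrapolation in the sample size

Fix $m\in\{k,2k\}$ and $0\le t,u\le L^3$. For positive semidefinite $T$ of any size, put
$$f(T)=f_{t,u}(T)\,\big[1-\vartheta(n^\varepsilon\det(I-tT))\big]\,\vartheta(n^{-2\varepsilon}\operatorname{tr}T).$$
This depends only on the nonzero eigenvalues of $T$. Since $m\ge10/\varepsilon$,
$$f(T)=f_{t,u}(T)+O(n^{-5})\quad\text{if }\operatorname{tr}T\le n^{2\varepsilon}.\tag{8}$$

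Give Hermitian matrices the Hilbert norm $|H|_*=((\operatorname{tr}H)^2+|H|^2)^{1/2}$. The function $f$ is smooth, and
$$|D^jf(T)[H,\dots,H]|\le C_j\big(n^{4\varepsilon}|H|_*\big)^j\qquad(T\succeq0).\tag{9}$$
To see this, note that on the support of $f$ we have $|T|\le2n^{2\varepsilon}$ and $\|(I+\lambda T)^{-1}\|\le n^\varepsilon$ for $\lambda\in\{-t,u\}$. The first derivative of $\log\det(I+\lambda T)$ is
$$\lambda\operatorname{tr}H-\lambda^2\operatorname{tr}[(I+\lambda T)^{-1}TH].$$
For $j\ge2$, its $j$-th derivative has modulus at most $(j-1)!\,(|\lambda|n^\varepsilon|H|)^j$. Finally, $f$ is a function with bounded derivatives of these two log-determinants and of $n^{-2\varepsilon}\operatorname{tr}T$. This proves (9).

For $S\subset[N]$ of size $s$, define
$$\mathcal K_S=Df(H_S)[H_S]+\frac1{2s^2}\sum_{i\in S}D^2f(H_S)[H_i,H_i].$$
The trace cutoff and (9) show that $|\mathcal K_S|\le n^{O(\varepsilon)}$ always.

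**Lemma 11.** Let $s_j=j\lceil n^{12\varepsilon}\rceil$ for $1\le j\le k$. There are weights $w_j=O(1)$, independent of the entry law, such that
$$\mathbb Ef(H_{[N]})=\sum_jw_j\,\mathbb Ef(H_{[s_j]})+O(n^{-3}),\qquad \mathbb E\mathcal K_{[N]}=\sum_jw_j\,\mathbb E\mathcal K_{[s_j]}+O(n^{-3}).$$

*Proof.* By exchangeability we may replace $[s]$ by a uniformly random $s$-subset $S$. Fix $B$ satisfying Lemma 6, so that $|H_i|_*\le2n^\varepsilon$. The remaining $B$ contribute $O(n^{-3})$.

Hoeffding's theorem [H, Theorem 4] says that a convex function of a sample sum has no larger mean without replacement than with replacement. Together with the Marcinkiewicz–Zygmund inequality, it gives, for any real linear functional $\ell$ and any $j\ge2$,
$$\mathbb E_S|\ell(H_S-H_{[N]})|^j\le C_js^{-j/2}\frac1N\sum_i|\ell(H_i)|^j.$$
Averaging over a standard Gaussian functional $\ell$ for the norm $|\cdot|_*$ gives
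$$\mathbb E_S|H_S-H_{[N]}|_*^j\le C_j(n^\varepsilon s^{-1/2})^j.$$

In both $f(H_S)$ and $\mathcal K_S$, replace $f$ by its Taylor polynomial of degree $k-1$ at $H_{[N]}$. For $s=N$ this changes nothing. For $s\ge s_1$, by (9), it changes the expectations by at most
$$Cn^{O(\varepsilon)}(n^{5\varepsilon}s^{-1/2})^{k-2}=O(n^{-3}).$$

After the replacement, each statistic is a sum of terms
$$s^{-j}\sum_{i_1,\dots,i_j\in S}c(i_1,\dots,i_j),\qquad0\le j<k,$$
whose coefficients do not depend on $S$ or $s$. A tuple with $d$ distinct indices lies in $S$ with probability $\prod_{i=0}^{d-1}\frac{s-i}{N-i}$. So each expectation is a polynomial in $1/s$ of degree less than $k$, valid for all $1\le s\le N$.

Lagrange interpolation expresses its value at $1/N$ through its values at the points $1/s_j$. The weights are
$$w_j=\prod_{i\ne j}\frac{s_1/N-1/i}{1/j-1/i}=O(1).\qquad∎$$

### 5.3 Proof of Proposition 10

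Write $\mathbb E^\gamma$ for the expectation when $B$ is Gaussian. We first show that for $s=s_j$,
$$\mathbb Ef(H_{[s]})=\mathbb E^\gamma f(H_{[s]})+\frac\kappa n\,\mathbb E^\gamma\mathcal K_{[s]}+O(\mathcal E).\tag{10}$$

Use $U$ and $M$ as in (4), and put $q=s+m$ and $\Pi=UU^*$. Condition on the last $N-s$ columns of $B$. Except with probability $O(n^{-4})$, they have full rank and $\max_a\Pi_{aa}\le Cn^{-1+13\varepsilon}$. Then $f(H_{[s]})=h(M)$, where
$$h(M)=f\big(\tfrac N{ns}(M^*M)^{-1}\big),$$
extended by 0 to rank-deficient $q\times s$ matrices.

On the support of $h$, the matrix $W=(M^*M)^{-1}$ has norm at most $n^{O(\varepsilon)}$. Since $\|MW^{1/2}\|=1$, a Neumann expansion bounds the $j$-th derivative of $W$ in unit directions by $C_j\|W\|^{1+j/2}$ in operator norm. Together with (9) and the bound on $\Pi_{aa}$, this shows that $h(M)$ is a tame function of the first $s$ columns. We apply Lemma 7 to it.

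The function $h$ is invariant under permutations and sign changes of columns, and under unitary multiplication on the left. Evenness in each column kills the terms $\mathcal A_a$. It also kills the terms $\mathcal A_a\mathcal A_b$ whose two entries lie in different columns.

For a Gaussian $q\times s$ matrix $G$, the function $\phi(v)=\mathbb Eh(G+ve_1^*)$ is radial. Its Taylor expansion is therefore
$$\phi(v)=b_0+b_1|v|^2+b_2|v|^4+b_3|v|^6+\cdots,\qquad |b_2|,|b_3|\le n^{O(\varepsilon)}.$$
The $\mathcal B$ terms sum to $s\kappa b_2\sum_a\Pi_{aa}^2$.

The remaining $\mathcal A\mathcal A$ terms sum to $O(n^{-1+O(\varepsilon)})$, which is $O(\mathcal E)$ if $p\le4$. Suppose that $p>4$, and let $\xi'$ be an independent copy of $\xi$. The term for rows $a\ne b$ of one column is the mean of the part of $b_3|\xi U^*e_a+\xi'U^*e_b|^6$ that is cubic in each of $\xi$ and $\xi'$. This mean is
$$b_3\,\mathbb E\big[8z^3+12z|\xi\xi'|^2\Pi_{aa}\Pi_{bb}\big],\qquad z=\operatorname{Re}(\bar\xi\xi'\Pi_{ab}).$$
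It is a homogeneous cubic in a $2\times2$ block of $\Pi$, and it changes sign under conjugation by $\operatorname{diag}(1,-1)$. By Lemma 9, its average over $\Pi$ is $O(n^{-7/2+O(\varepsilon)})$. So these terms contribute $O(\mathcal E)$ in total.

Averaging over $\Pi$ and using Lemma 9 again, we get
$$\mathbb Ef(H_{[s]})=\mathbb Eh(G)+\frac\kappa n\,s\,q(q+2/\beta)\,b_2+O(\mathcal E).$$
For Gaussian $B$ the matrix $M$ is exactly Gaussian, so $\mathbb Eh(G)=\mathbb E^\gamma f(H_{[s]})$.

It remains to identify $b_2$. Multiplying the first column of $B$ by $\sqrt{1+y}$ divides $H_1$ by $1+y$ and leaves the other $H_i$ unchanged. Hence, for $0\le y\le1$,
$$\mathbb E\phi(\sqrt y\,\mathbf g)=\mathbb E^\gamma f\Big(H_{[s]}-\frac y{1+y}\frac{H_1}s\Big).$$
Compare the coefficients of $y^2$, using $\mathbb E|\mathbf g|^4=q(q+2/\beta)$. The trace cutoff and (9) justify differentiating under the expectation. We find $s\,q(q+2/\beta)b_2=\mathbb E^\gamma\mathcal K_{[s]}$, which proves (10).

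Now take the combination of (10) with the weights $w_j$, and apply Lemma 11 to both entry laws. This gives (10) with $s=N$. On the event of Lemma 6,
$$\mathcal K_{[N]}=Df(H_{[N]})[H_{[N]}]+O(n^{-1+O(\varepsilon)}).$$
Taylor's formula and (8) then give
$$\mathbb Ef_{t,u}(H_{[N]})=\mathbb E^\gamma f_{t,u}\big((1+\kappa/n)H_{[N]}\big)+O(\mathcal E)\qquad(u\le L^3).$$
For $u>L^3$, both expectations are negligible by (3).

Put $t'=(1+\kappa/n)t$, so that $f_{t,tr}((1+\kappa/n)T)=f_{t',t'r}(T)$. When $tr\le L^3$, replacing $t$ by $t'$ changes the exponential factor in (7) by $O(L^3/n^2)$. Integrating over $r$, and using (7) for both entry laws, proves the proposition. ∎

## 6. Removing the Gaussian columns

**Proposition 12.** For $0<t\le L^3$, we have $\Phi_0(t)-2\Phi_k(t)+\Phi_{2k}(t)=O(\mathcal E)$.

### 6.1 An arithmetic estimate

Let $\varphi(x)=\mathbb Ee^{i\operatorname{Re}(\bar x\xi)}$, let $\xi'$ be an independent copy of $\xi$, and put
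$$\|x\|_\xi=(1-|\varphi(x)|^2)^{1/2}=2^{-1/2}\big\|1-e^{i\operatorname{Re}(\bar x(\xi-\xi'))}\big\|_{L^2},\qquad \Delta(z)=\sum_a\|z_a\|_\xi^2.$$
The function $\|\cdot\|_\xi$ is even and subadditive. There is $c_0>0$ such that $\|x\|_\xi\ge c_0|x|$ for $|x|\le c_0$. Also $\|x\|_\xi^2\le\min(1,|x|^2/\beta)$. It follows that the characteristic functions of both $\xi$ and $\gamma$ have modulus at most $e^{-\|x\|_\xi^2/2}$.

Put $\eta=4\varepsilon$. Call $z\in\mathbb F^n$ *flat* if $\|z\|_\infty\le n^{-1/2+\eta}|z|$.

**Lemma 13.** Let $B$ be an iid $n\times(n-2k)$ matrix. W.o.p., every flat $z$ with $|z|\le n^2$ and $|B^*z|\le n^{1-3\eta}$ satisfies
$$\Delta(z)\ge\min(c_0^2|z|^2,\,n^{1-8\eta}).\tag{11}$$

*Proof.* Let $\mathcal Z$ be the deterministic set of flat $z$ with $|z|\le n^2$ that violate (11). Each such $z$ has $\|z\|_\infty>c_0$, and hence $|z|>c_0n^{1/2-\eta}$.

Call $z\in\mathcal Z$ *minimal* if $\theta z\notin\mathcal Z$ for all $\theta\in\mathbb F$ with $|\theta|\le\frac12$. Every $z\in\mathcal Z$ has a minimal multiple $\theta z$ with $|\theta|\le1$. So it suffices to rule out minimal vectors with $D\le|z|\le2D$, for $O(\log n)$ values of $D$ in $[c_0n^{1/2-\eta},n^2]$.

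Partition $\mathbb F^n$ into real cubes of side $c_0/2$. From each cube that contains such a minimal vector, choose one and call it $w$. A volume bound shows that at most $(CDn^{-1/2+\eta})^{\beta n}$ vectors are chosen. If $z\in\mathcal Z$ lies in the cube of $w$, then
$$c_0|z-w|\le\Delta(z-w)^{1/2}\le2n^{1/2-4\eta}.$$

By the inequalities of Markov and Chernoff, w.o.p. all but $2n^{1-\eta}$ columns satisfy $|X_j|^2\le n^{1+\eta}$. Let $\hat B$ consist of those columns. The matrix Chernoff bound [Tr] states that a sum of independent positive semidefinite $n\times n$ matrices, each of norm at most $R$, has norm at least $x$ with probability at most $n(e\mu/x)^{x/R}$. Here $\mu$ bounds the norm of the mean and $x\ge e\mu$. With $R=n^{1+\eta}$ and $\mu=n$, it gives $\|\hat B\|\le n^{1/2+\eta}$ w.o.p.

On these events, $|B^*z|\le n^{1-3\eta}$ implies $|\hat B^*w|\le Cn^{1-3\eta}$. Hence $|X_j^*w|\le r:=n^{1/2-2\eta}$ for all but $3n^{1-\eta}$ columns.

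Esseen's concentration inequality and the minimality of $w$ give
$$\mathbb P(|X_j^*w|\le r)\le Cr^\beta\int_{|\theta|\le1/r}e^{-\Delta(\theta w)/2}\,d\theta\le C(r/D)^\beta.$$
A union bound over $w$ and over the set of exceptional columns gives the probability bound
$$(CDn^{-1/2+\eta})^{\beta n}\,2^n\,(Cr/D)^{\beta(n-4n^{1-\eta})}=n^{-\beta\eta n+o(n)}.\qquad∎$$

### 6.2 Reduction to a fixed quadratic form

Use the notation of (6) with $m=2k$. Split $\mathbf X$ into two blocks of $k$ columns. Each block has independent entries, either all of law $\xi$ or all of law $\gamma$. This gives four laws, under which (6) has probabilities $\Phi_0,\Phi_k,\Phi_k,\Phi_{2k}$.

Fix $B$ satisfying (3) and Lemmas 6 and 13. This excludes probability $O(n^{-4})$, and it ensures that $x_1\ge n^{-\varepsilon}$. We shall bound the alternating sum of the four conditional probabilities. If $x_1\le t$, all four vanish.

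Suppose that $t<x_1\le t+n^{-2\varepsilon}$. Then $t/(x_1-t)\ge n^\varepsilon/2$, so (6) requires
$$|U^*X_l|^2\ge\tfrac12n^\varepsilon|v_1^*X_l|^2$$
for every column $X_l$ of $\mathbf X$. For one column, this forces $|U^*X_l|^2\ge\frac12n^{\varepsilon/2}$ or $|v_1^*X_l|\le n^{-\varepsilon/4}$. By (3), $\|v_1\|_\infty^2\le CL^2/n$. So Markov's inequality and Lemma 5 bound the probability for one column by $Cn^{-\varepsilon/4}$. The $2k$ columns are independent, and all four probabilities are $O(n^{-5})$.

We may therefore assume that $x_1-t\ge n^{-2\varepsilon}$. Then $(x_j+L^2)/(x_j-t)\le2L^3n^{2\varepsilon}$ for all $j$. Together with (3), this gives
$$\|Q\|\le n^{2\varepsilon},\qquad Q_{aa},\ (UU^*)_{aa}\le n^{-1+3\varepsilon},\qquad QBB^*Q\preceq n^{-1+3\varepsilon}Q.\tag{12}$$

The pair $V=(Y,Z)$ takes values in a Euclidean space of bounded dimension. Put $\nu(dv)=\chi(v)\,\mathbb P(V\in dv)$.

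**Lemma 14.** Let $\omega_1=n^{3/2-16\varepsilon}$. There is $\omega_0=n^{O(\varepsilon)}$ such that, for each of the four laws, $\hat\nu(\omega)$ is negligible uniformly in $\omega_0\le|\omega|\le\omega_1$.

*Proof.* Write $\omega=(\zeta,\Theta)$ with $\Theta$ Hermitian, so that $\langle\omega,V\rangle=\operatorname{Re}\operatorname{tr}(\zeta^*Y)+\operatorname{tr}(\Theta Z)$.

*Large $\Theta$.* We claim that $\Psi(\omega)=\mathbb Ee^{i\langle\omega,V\rangle}$ is negligible whenever $n^{20\varepsilon}\le|\Theta|\le2\omega_1$.

Choose $l,l'$ with $|\Theta_{l'l}|\ge|\Theta|/m$. Let $J$ contain each row index independently with probability $\rho=n^{-9\eta}$. Form $\mathbf X'$ by resampling each entry $\mathbf X_{al}$ with $a\in J$ and $|\mathbf X_{al}|\le K_0$, from its law conditioned on that inequality. Given $J$, the resampled positions and all the other entries, $\mathbf X$ and $\mathbf X'$ are independent and identically distributed. By Cauchy–Schwarz,
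$$|\Psi(\omega)|^2\le\mathbb Ee^{i\langle\omega,V(\mathbf X)-V(\mathbf X')\rangle}.$$

Write $\mathbf X-\mathbf X'=ye_l^*$. Given $J$ and the rows of both matrices in $J$, the phase is affine in the remaining rows. Its coefficient vector in column $l'$ is $z=2\bar\Theta_{l'l}Qy$. Therefore
$$|\Psi(\omega)|^2\le\mathbb E\exp\Big(-\frac12\sum_{a\notin J}\|z_a\|_\xi^2\Big).\tag{13}$$

The $y_a$ are independent, symmetric and bounded by $2K_0$. They have variance $O(\rho)$ and satisfy the hypothesis of Lemma 5. Using (12), the following hold w.o.p.

- $|J|\le2\rho n$, by Chernoff's bound.
- $\|Qy\|_\infty\le\sqrt\rho\,n^{-1/2+3\varepsilon}$, by Bernstein's inequality, since $(Q^2)_{aa}\le n^{-1+5\varepsilon}$.
- $y^*Qy\le n^{4\varepsilon}$, by Talagrand's inequality. Hence $|B^*Qy|^2\le n^{-1+7\varepsilon}$.
- $|Qy|\ge cL^{-2}\sqrt\rho$. For this, apply Lemma 5 with $r=\sqrt\rho$ to the projection onto the $v_j$ with $x_j\le CL^2$. By (3), that projection has rank at least $cL$ and diagonal $O(L/n)$.

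Consequently $z$ is flat, $n^\varepsilon\le|z|\le n^2$, and $|B^*z|\le n^{1-3\eta}$. So (11) applies. The indices in $J$ contribute at most $2\min(n^{-7\eta}|z|^2,n^{1-9\eta})$ to $\Delta(z)$, which is less than half of the bound in (11). Thus (13) proves the claim.

The Fourier transform of $\chi$ has bounded $L^1$ norm and negligible mass outside the unit ball. Hence $\hat\nu$ is negligible for $2n^{20\varepsilon}\le|\Theta|\le\omega_1$.

*Small $\Theta$.* Suppose that $|\Theta|\le2n^{20\varepsilon}$. By Lemma 8, $g=\chi(V)e^{i\operatorname{tr}(\Theta Z)}$ is tame, with $\tau=n^{-1/2+C_1\varepsilon}$ for an absolute $C_1\ge20$. Put $\omega_0=n^{(C_1+1)\varepsilon}$.

We have $\hat\nu(\omega)=\mathbb E[g\,\mathsf e]$, where $\mathsf e=e^{i\operatorname{Re}\operatorname{tr}((U\zeta)^*\mathbf X)}$. If $\omega_0\le|\omega|\le\omega_1$, then some column $z$ of $U\zeta$ has $c\omega_0\le|z|\le\omega_1$. This vector is flat and satisfies $B^*z=0$. So (11) gives $\Delta(z)\ge c\omega_0^2$.

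Fix an integer $d$ and put $\ell=\lceil n^{1+\varepsilon}\omega_0^{-2}\rceil$. Distribute the indices of the $d\ell$ largest terms of $\Delta(z)$ cyclically, in decreasing order of the terms, among sets $J_1,\dots,J_d$. The $d$ resulting sums differ by at most 1. So each is at least $\ell\Delta(z)/n-1\ge cn^\varepsilon$.

Let $\mathsf E_J$ average over the entries with row index in $J$, in the column of $\mathbf X$ corresponding to $z$. These operators are commuting orthogonal projections on $L^2$. Put $\mathsf P=\prod_j(1-\mathsf E_{J_j})$. Then
$$\|(1-\mathsf P)\mathsf e\|_2\le\sum_j\|\mathsf E_{J_j}\mathsf e\|_2\le d\,e^{-cn^\varepsilon}.$$
The Efron–Stein inequality $1-\mathsf E_J\preceq\sum_{a\in J}(1-\mathsf E_{\{a\}})$ gives
$$\|\mathsf Pg\|_2^2\le\sum_{a_1\in J_1,\dots,a_d\in J_d}\Big\|\prod_j(1-\mathsf E_{\{a_j\}})g\Big\|_2^2\le C_dn^{O(\varepsilon)}(\ell\tau^2)^d.$$
In the last step we bounded each mixed difference by a mixed derivative times the product of the increments. Since $\ell\tau^2\le2n^{-\varepsilon}$ and $d$ is arbitrary, $\mathbb E[g\,\mathsf e]$ is negligible. ∎

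### 6.3 Proof of Proposition 12

Let $\Omega=\{(Y,Z):Y^*Y\succ\frac tnI+tZ\}$, a subset of a Euclidean space of bounded dimension $d$. By Lemma 8, $\mathbb P(V\in\Omega)=\nu(\Omega)+O(\mathcal E)$.

Choose radial Schwartz functions $\psi$ and $\varrho$ as follows. The transform $\hat\psi$ equals 1 on the unit ball, and $\varrho$ is a probability density whose transform is supported in the unit ball. Put $\psi_0=\omega_0^d\psi(\omega_0\,\cdot)$ and $\varrho_1=\omega_1^d\varrho(\omega_1\,\cdot)$.

By Lemma 14 and Fourier inversion, $\nu*\varrho_1-\nu*\varrho_1*\psi_0$ is uniformly negligible. Both terms have negligible mass outside the ball of radius $n$. So the difference is also negligible in $L^1$.

Let $\Omega_-$ and $\Omega_+$ be the inner and outer parallel sets of $\Omega$ at distance $b=n^\varepsilon/\omega_1$. Up to negligible errors,
$$\mathbf 1_{\Omega_-}*\varrho_1\le\mathbf 1_\Omega\le\mathbf 1_{\Omega_+}*\varrho_1,$$
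and the three functions agree outside the $2b$-neighbourhood $\mathcal N$ of $\partial\Omega$. Integrating against $\nu$ and using the $L^1$ estimate, we get
$$\Big|\nu(\Omega)-\int\mathbf 1_\Omega*\psi_0\,d\nu\Big|\le\big\|\mathbf 1_{\mathcal N}*|\psi_0|\big\|_\infty+\text{negligible}.\tag{14}$$

The boundary $\partial\Omega$ lies in the zero set of $\det(Y^*Y-\frac tnI-tZ)$, a nonzero polynomial of bounded degree. By Wongkew's theorem [Wo], the $2b$-neighbourhood of such a set meets any ball of radius $R\ge b$ in volume at most $CbR^{d-1}$, where $C$ depends only on the degree and on $d$. Summing over dyadic balls of radius at least $1/\omega_0$ bounds the right side of (14) by $Cb\,\omega_0=O(n^{-3/2+O(\varepsilon)})$.

Thus, under each of the four laws,
$$\mathbb P(V\in\Omega)=\mathbb Eg(\mathbf X)+O(\mathcal E),\qquad g=\chi(V)\,(\mathbf 1_\Omega*\psi_0)(V).$$
The function $g$ is the same for all four laws, and it is tame by Lemma 8. Changing the sign of one block of $\mathbf X$ acts on $V$ by a linear isometry that preserves $\Omega$. So $g$ is even in each block.

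Apply Lemma 7 four times and take the alternating sum. All terms cancel, except the terms $\mathcal A_a\mathcal A_b$ with one entry in each block. Their Gaussian expectations vanish by evenness. Averaging over $B$ completes the proof. ∎

## 7. Proof of Theorem 2

Propositions 10 and 12 give
$$1-F_n(t)=\Phi_n\big((1+\kappa/n)t\big)+O(\mathcal E)\qquad(0<t\le L^3).\tag{15}$$
We evaluate $\Phi_n$ using (7) with $m=n$. In the complex case, $\Phi_n(t)=e^{-t}$.

In the real case, the identity $\mathbb Ee^{-x^2/(2\gamma^2)}=e^{-x}$ for $x\ge0$ gives
$$\Phi_n(t)=e^{-t/2}\,\mathbb Ee^{-\sqrt t\,(1+y)},\qquad y=|\mathbf g|/\sqrt n-1,\quad \mathbf g\in\mathbb R^n.$$
Here $\mathbb Ey=-\frac1{4n}+O(n^{-2})$, $\mathbb Ey^2=-2\mathbb Ey$, and $\mathbb E|y|^3=O(n^{-3/2})$. Since $1+y\ge0$, Taylor's formula gives, uniformly in $t$,
$$\Phi_n(t)=e^{-t/2-\sqrt t}\Big(1+\frac{\sqrt t+t}{4n}\Big)+O(n^{-3/2})=1-F(t)+\frac{tF'(t)}{2n}+O(n^{-3/2}).$$

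The functions $t\partial_tF$ and $(t\partial_t)^2F$ are bounded. So (15) becomes
$$F_n(t)=F(t)+\frac{\kappa-\frac12\mathbf 1_{\{\beta=1\}}}{n}\,tF'(t)+O(\mathcal E).$$
This extends to $t>L^3$. Indeed, for such $t$ we have $1-F_n(t)\le1-F_n(L^3)=O(\mathcal E)$, while $1-F(t)$ and $tF'(t)$ are negligible.

For $p>4$ the numerator equals $\alpha$. For $p\le4$ the correction is absorbed in the error. Choosing $\varepsilon$ small in terms of $\delta$ proves the theorem. ∎
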